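# A converse to Sunada's theorem for locally perturbed manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sunada's theorem produces isospectral Riemannian manifolds as quotients of one manifold by two almost conjugate groups. Such a pair stays isospectral when a small ball of the common base is deformed, that is, when the same deformation is made in finitely many isometric balls of the two manifolds. We prove that this property characterises Sunada's construction among closed manifolds of dimension at least two. Small conformal deformations, or small potentials, already suffice. No common cover, symmetry or curvature condition is assumed. Consequently, for every other pair a generic deformation of this kind destroys isospectrality. The proof combines trace identities for Green's functions, unique continuation for the wave equation and the Boundary Control method.

## 1. Introduction

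### 1.1. Marked manifolds and Sunada pairs

Let $M_1$ and $M_2$ be closed connected smooth Riemannian manifolds of dimension $n\ge2$. They are *isospectral* if their Laplacians on functions have the same eigenvalues with the same multiplicities. Let $(B,g_B)$ be a Riemannian manifold diffeomorphic to an open $n$-ball.

**Definition 1.** A *marking* of $(M_1,M_2)$ consists of two non-empty finite families of isometric embeddings
$$\iota_a:B\to M_i,\qquad a\in A^i,\quad i=1,2,$$
with pairwise disjoint images. The elements of $A=A^1\sqcup A^2$ are called *sheets*.

If $h$ is a metric on $B$ equal to $g_B$ outside a compact set, $M_i[h]$ denotes $M_i$ with its metric replaced by $h$ in every ball $\iota_a(B)$. If $q\in C_c^\infty(B)$ is real, $q_i$ denotes the function on $M_i$ equal to $q\circ\iota_a^{-1}$ on each $\iota_a(B)$ and to zero elsewhere.

**Definition 2.** The manifolds $M_1,M_2$ form a *Sunada pair* if there are a closed connected Riemannian manifold $\widehat M$, a finite group $\Gamma$ of its isometries, and subgroups $H_1,H_2$ acting freely, such that:

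- $M_i$ is isometric to $H_i\backslash\widehat M$;
- $H_1$ and $H_2$ are *almost conjugate*, that is, each conjugacy class of $\Gamma$ meets them in the same number of elements.

A marking is a *Sunada marking* if these objects can be chosen together with isometric embeddings $\beta_1,\dots,\beta_m:B\to\widehat M$ such that:

- the balls $\gamma\beta_j(B)$, $\gamma\in\Gamma$, $1\le j\le m$, are pairwise disjoint;
- the maps $\iota_a$, $a\in A^i$, are exactly the projections to $M_i$ of the maps $\gamma\beta_j$.

Thus a Sunada marking consists of all the lifts of finitely many balls in the regular part of the orbifold $\Gamma\backslash\widehat M$. In this paper we show that such markings can be recognised from spectra alone.

### 1.2. The main results

Fix an open ball $B_0$ with compact closure in $B$. Let $\mathcal X$ be the Fréchet space of real smooth functions on $B$ supported in $\overline{B_0}$.

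**Theorem 1.** *For a marking of $(M_1,M_2)$ the following are equivalent.*

*(i) It is a Sunada marking.*

*(ii) $M_1[h]$ and $M_2[h]$ are isospectral for every $h$.*

*(iii) $M_1[e^{2\varphi}g_B]$ and $M_2[e^{2\varphi}g_B]$ are isospectral for all $\varphi$ in some non-empty open subset of $\mathcal X$.*

*(iv) The operators $-\Delta+q_1$ on $M_1$ and $-\Delta+q_2$ on $M_2$ are isospectral for all $q$ in some neighbourhood of $0$ in $\mathcal X$.*

That (i) implies the other statements is Sunada's theorem. The converse implications give the following dichotomy.

**Corollary 1.** *The manifolds $M_1,M_2$ form a Sunada pair if and only if they admit a marking satisfying (ii). If they do not form a Sunada pair, then for every marking the metrics $h$ for which $M_1[h]$ and $M_2[h]$ are isospectral form a closed nowhere dense subset of the space of metrics equal to $g_B$ outside $B_0$, with the $C^\infty$ topology.*

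**Corollary 2.** *Suppose a marking satisfies (ii), (iii) or (iv). Then $M_1$ and $M_2$ have a common finite Riemannian cover. They are isometric if one of them is simply connected, or if $|A^1|\le6$.*

The number six is optimal, since there are non-isometric Sunada pairs of index seven [Bu].

**Remark 1.** The theorem concerns pairs which remain isospectral under perturbation. It does not classify all isospectral pairs. In particular, it does not decide whether isospectral hyperbolic surfaces are commensurable. Manifolds with boundary are not treated.

**A note on notation.** We write $M=M_1\sqcup M_2$, with metric $g$ and distance $d$, the distance between the two components being infinite. The number $\rho$ is one tenth of the injectivity radius of $M$, and $\mathbb B_r$ is the open ball of radius $r$ about $0$ in $\mathbb R^n$.

### 1.3. Earlier results and outline of the paper

Sunada's theorem was proved in [Su] and extended to non-free actions of $\Gamma$ by Bérard [Bé]. Its literal converse is false. Among the hyperbolic examples of Vignéras [Vi] there are pairs with no common orbifold quotient; see [Ch, CP]. Gordon's examples [Go] are not locally isometric, and Schueth's [Sc] are simply connected. The question to what extent a converse holds is posed by Brooks in [Br1], and is studied for regular graphs in [Br2].

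The closest earlier result is the generic converse of Pesce [Pe]. For a given action of a finite group on a closed manifold, he found an open dense set of invariant metrics for which isospectral quotients come only from almost conjugate subgroups. Cornelissen and Peyerimhoff [CP] characterise almost conjugacy by spectra of twisted Laplacians. Both works start from a common cover with a group action, and [CP] singles out the case without a common quotient as the main open question for twisted spectra. Theorem 1 is a generic converse in which the cover and the group are conclusions.

With one sheet in each manifold, Theorem 1 is a Borg–Levinson theorem. For Robin boundary conditions a result of that kind is due to Kurylev, Lassas and Weder [KLW]. It rests on the Boundary Control method of Belishev and Kurylev [Be, BeK, KKL] and on Tataru's unique continuation theorem [Ta]. Our Lemma 4 is a local form of this method. As in Bosi, Kurylev and Lassas [BKL], it uses projections onto domains of influence to obtain the distance functions from the points of a small interior ball. The passage from spectral invariants of a matrix family to traces of words in Section 4.3 follows an idea familiar for matrix pencils; see [KV]. The field of Section 2.2 comes from Mikusiński's operational calculus [Mi].

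With several sheets the Boundary Control method does not apply directly, because a perturbation acts on all the sheets at once. From the spectra we first obtain only a matrix which intertwines the two matrices of Green's functions. It depends on the spectral parameter, and the relation holds only modulo kernels of finite rank. The main step is to show that even this weak relation prevents the local isometries between the sheets from having a boundary.

Section 2 contains preliminaries, and Section 3 the facts needed about the wave equation. In Section 4 we compute the intertwining matrix. In Section 5 we continue the local isometries. Section 6 proves Theorem 1 and its corollaries.

## 2. Geometric and algebraic preliminaries

### 2.1. Normal coordinates

A *frame* at $x\in M$ is a linear isometry $e:\mathbb R^n\to T_xM$. Put
$$\pi^e(\xi)=\exp_x(e\xi),\qquad g^e=(\pi^e)^*g\quad\text{on }\mathbb B_\rho .$$
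For $R\in O(n)$ we have $\pi^{eR}(\xi)=\pi^e(R\xi)$.

We use Cartan's theorem [dC, Ch. 8, Thm. 2.1] in the following form. Transport $e$ and $e'$ parallel along the geodesics $u\mapsto\pi^e(u\theta)$ and $u\mapsto\pi^{e'}(u\theta)$. If the curvature tensor has the same components in the two transported frames for all unit vectors $\theta$ and all $0\le u<r\le\rho$, then $g^e=g^{e'}$ on $\mathbb B_r$.

**Lemma 1.** *Let $p\in\mathbb B_\rho\setminus\{0\}$, and let $x$ lie on the open segment from $0$ to $p$. Suppose $\Psi$ is a local isometry from a neighbourhood of $[x,p]$ in $(\mathbb B_\rho,g^e)$ into $(\mathbb B_\rho,g^{e'})$, equal to the identity near $x$. Then $g^e=g^{e'}$ near $p$.*

**Proof.** Radial segments are unit speed geodesics for both metrics. The map $\Psi$ fixes an initial piece of every radial segment close to $[x,p]$, and hence fixes the whole segment. So $\Psi$ is the identity near $p$. $\square$

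### 2.2. Green's functions and a valued field

Let $\mathcal R$ be the ring of polynomially bounded holomorphic functions on $\{\operatorname{Re}\kappa>1\}$ which are real for real $\kappa$. Each $f\in\mathcal R$ is the Laplace transform of a distribution supported in $[0,\infty)$. Let $v(f)$ be the infimum of its support, with $v(0)=\infty$. We have
$$v(f+f')\ge\min(v(f),v(f')),\qquad v(ff')=v(f)+v(f').$$
The second formula is Titchmarsh's theorem; it follows from [Hö, Thm. 4.3.3] by truncation. Therefore $v$ extends to a valuation on the field of fractions $\mathbb K$ of $\mathcal R$.

An identity in $\mathbb K$ can be checked at *generic* $\kappa$, meaning all real $\kappa>1$ outside a discrete set. A sum of squares in $\mathbb K$ vanishes only if every term does. The element $e^{-\sqrt\kappa}$ has valuation zero and decays faster than any power of $|\kappa|$.

Let $G(x,y)$ be the kernel of $(-\Delta+\kappa^2)^{-1}$ on $M$. Off the diagonal, $G$ and its derivatives belong to $\mathcal R$, with locally uniform bounds. It is the Laplace transform of the wave kernel, so finite speed of propagation gives
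$$v(G(x,y))\ge d(x,y).\tag{1}$$
In particular $G$ decays exponentially off the diagonal as $\kappa\to+\infty$. For fixed $\kappa$, the function $G$ and its gradient are asymptotic near the diagonal to the Euclidean fundamental solution $G_{\rm eu}$ of $-\Delta$ and its gradient.

We also use Aronszajn's theorem [Ar]: a solution of a second order elliptic equation with smooth real coefficients on a connected manifold vanishes identically if it vanishes to infinite order at one point.

### 2.3. Kernels of finite rank

Let $\Omega,\Omega'$ be connected Riemannian $n$-manifolds, with finitely many local isometries $\pi_a:\Omega\to M$ and $\pi'_b:\Omega'\to M$. Consider a kernel
$$K(x,y)=\sum_{a,b}c_{ab}\,G(\pi_ax,\pi'_by),\qquad c_{ab}\in\mathbb K,$$
defined where $\pi_ax\ne\pi_b'y$ for all $a,b$. It has *rank at most $r$* on $U\times V$ if $\det(K(x_i,y_j))_{i,j=0}^r=0$ whenever $x_i\in U$, $y_j\in V$ and all the entries are defined.

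A family of frames $(e_a)$ of $M$ is *accessible from $\Omega$* if there are a non-empty open cone $\mathcal C\subset\mathbb R^n\setminus\{0\}$, a number $\eta>0$ and a continuous map $j:\mathcal C\cap\mathbb B_\eta\to\Omega$ with $\pi_a\circ j=\pi^{e_a}$ for all $a$. For example, $e_a=d\pi_a\circ f$ is accessible for any frame $f$ of $\Omega$. The definition also allows frames at ideal boundary points of $\Omega$.

**Lemma 2.** *Suppose $K$ has finite rank on a product of non-empty open sets. Then it has finite rank on $\Omega\times\Omega'$. Moreover, if $(e_a)$ and $(e'_b)$ are accessible from $\Omega$ and $\Omega'$, then*
$$C_R:=\sum_{(a,b):\ e'_b=e_aR}c_{ab}=0\qquad\text{for every }R\in O(n).$$

**Proof.** Fix a generic $\kappa$. A minor of a given size is defined on the complement of finitely many closed submanifolds of codimension $n\ge2$ in a product of copies of $\Omega$ and $\Omega'$. This set is connected. The minor solves $(-\Delta+\kappa^2)u=0$ in each variable, and hence an elliptic equation on the product. By Aronszajn's theorem it either vanishes identically or is non-zero on a dense open set. This proves the first claim.

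Let $r$ be the exact rank of $K$ at this $\kappa$. Choose an invertible $r\times r$ matrix $(K(x_i,y_l))$ such that no $\pi'_by_l$ is a base point of any $e_a$, and no $\pi_ax_i$ is a base point of any $e_b'$. If $\Theta$ is its inverse, the vanishing of the bordered minors gives
$$K(x,y)=\sum_{i,l}K(x,y_l)\,\Theta_{li}\,K(x_i,y).$$
Let $j,j'$ be the maps in the definition of accessibility. The formula shows that $\nabla_\xi K(j(\xi),j'(\zeta))$ stays bounded as $\xi,\zeta\to0$ in the two cones.

Evaluate this gradient at $(\varepsilon\xi,\varepsilon\zeta)$, multiply by $\varepsilon^{n-1}$ and let $\varepsilon\to0$. Only the terms for which $e_a$ and $e'_b$ have the same base point survive. We obtain
$$\sum_RC_R\,\frac{\xi-R\zeta}{|\xi-R\zeta|^n}=0,$$
where the sum is finite. Fix $\zeta$ for which the points $R\zeta$ in this sum are distinct. By analyticity the identity holds for all $\xi$ other than these points. Letting $\xi\to R\zeta$ gives $C_R=0$. $\square$

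## 3. Wave equation: unique continuation and arrival times

We use Tataru's theorem in the following global form [Ta], [KKL, Thm. 3.16].

**Theorem 2.** *Let $O$ be a closed Riemannian manifold or a convex open geodesic ball in one. Let $w$ be a smooth solution of $\partial_t^2w=\Delta w$ on $O\times\mathbb R$ which vanishes on $V\times(t_0,t_1)$, with $V\subset O$ open. Then $w$ vanishes near every $(x,t)$ with $d(x,V)<\min(t-t_0,\,t_1-t)$.*

The first consequence describes the valuations of solutions without sources.

**Lemma 3.** *Let $O\subset M$ be a convex open geodesic ball. Let $N:O\to\mathbb K$ be a $\mathbb K$-linear combination of functions $x\mapsto G(\pi x,y)$, where $\pi:O\to M$ is an isometric embedding and $y\notin\pi(O)$. Put*
$$t_N(x)=\sup_{V}\ \inf_{x'\in V}v(N(x')),$$
*where $V$ runs over the neighbourhoods of $x$. Then:*

*(a) $t_N(x)\le t_N(z)+d(x,z)$ for all $x,z\in O$.*

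*(b) If the closed ball of radius $\delta$ about $x$ lies in $O$, there is $z$ with $d(x,z)=\delta$ and $t_N(z)\le t_N(x)-\delta$.*

**Proof.** Multiply $N$ by a common denominator of its coefficients and by $e^{-\sqrt\kappa}$. This shifts $t_N$ by a constant. Now $N$ is the Laplace transform of a smooth solution $w$ of the wave equation on $O\times\mathbb R$ which vanishes for $t<0$, and
$$t_N(x)=\inf\{t:(x,t)\in\operatorname{supp}w\}.$$
Claim (a) follows from Theorem 2.

Suppose (b) fails. Since $t_N$ is lower semicontinuous, there is $t_1>t_N(x)-\delta$ such that $w$ vanishes on the sphere of radius $\delta$ about $x$ for $t<t_1$. By uniqueness for the Dirichlet problem, $w$ vanishes in the whole ball for $t<t_1$. Finite speed of propagation then gives $t_N(x)\ge t_1+\delta$, a contradiction. $\square$

The second consequence is the local Boundary Control argument. We include the proof because we need a version with finite time.

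**Lemma 4.** *Let $0<\eta<r<\rho$, and let $e,e'$ be frames with $g^e=g^{e'}$ on $\mathbb B_\eta$. Suppose that*
$$v\big(G(\pi^e\xi,\pi^e\zeta)-G(\pi^{e'}\xi,\pi^{e'}\zeta)\big)\ge6r\qquad\text{for all distinct }\xi,\zeta\in\mathbb B_\eta .$$
*Then $g^e=g^{e'}$ on $\mathbb B_r$.*

**Proof.** Identify $\mathbb B_\rho$ with its images under $\pi^e$ and $\pi^{e'}$, and use primes for the objects belonging to $e'$. Put $C(t)=\cos(t\sqrt{-\Delta})$. The difference of the two Green's functions is smooth across the diagonal of $\mathbb B_\eta\times\mathbb B_\eta$. The assumption therefore gives
$$\langle C(t)\varphi,\psi\rangle=\langle C'(t)\varphi,\psi\rangle,\qquad |t|<6r,\quad\varphi,\psi\in C_c^\infty(\mathbb B_\eta).$$
Since $2C(t)C(s)=C(t+s)+C(t-s)$, the rule $C(t)\varphi\mapsto C'(t)\varphi$, for $|t|<3r$, defines a unitary map $\mathcal T$ between the closed spans.

Let $z\in\mathbb B_\eta$, and let $\sigma>0$ be small. The waves $C(t)\varphi$ with $\varphi\in C_c^\infty(B(z,\sigma))$ and $|t|<s-\sigma$ span a dense subspace of $L^2(B(z,s))$. Indeed, they lie in this space by finite speed of propagation. If $u$ is orthogonal to them, then $C(t)u$ vanishes on $B(z,\sigma)$ for $|t|<s-\sigma$. After mollifying in time, Theorem 2 gives $u=0$ on $B(z,s)$.

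Hence $\mathcal T$ maps $L^2(B(0,\eta+3r))$ onto $L^2(B'(0,\eta+3r))$, and $L^2(B(z,s))$ onto $L^2(B'(z,s))$ for $s\le3r$. It thus intertwines the operators of multiplication by $\min(d(z,\cdot),3r)$ and by $\min(d'(z,\cdot),3r)$, for all $z\in\mathbb B_\eta$.

Corresponding finite families of these operators have equal joint spectra. By compactness, for each $x\in\mathbb B_r\setminus\{0\}$ there is a point $x'$ with $d(z,x)=d'(z,x')$ for all $z\in\mathbb B_\eta$. The value and the gradient in $z$ at $z=0$ show that $x'=x$. So $d=d'$ on $\mathbb B_\eta\times\mathbb B_r$.

For $x\ne0$ and $z$ near $0$, the differentials of $d(z,\cdot)$ at $x$ have length one in both metrics, and they fill an open subset of the unit sphere. Hence the two metrics agree at $x$. $\square$

## 4. Computation of the intertwining matrix

In Sections 4 and 5 we assume that (iv) holds, or that (iii) holds on a neighbourhood of $0$. For distinct $x,y\in B$ put
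$$\mathbf G_i(x,y)=\big(G(\iota_ax,\iota_by)\big)_{a,b\in A^i}.$$
Then $\mathbf G_i(x,y)^{\sf T}=\mathbf G_i(y,x)$. Our goal is the following statement.

**Proposition 1.** *There is an invertible matrix $T=(T_{ba})_{b\in A^2,\,a\in A^1}$ over $\mathbb K$ such that every entry of $T\mathbf G_1-\mathbf G_2T$ has finite rank on $B\times B$.*

### 4.1. Sums over cycles

For $m\ge4$ and distinct points $x_1,\dots,x_m\in B_0$, define
$$F_i=\sum_\sigma\operatorname{tr}\big[\mathbf G_i(x_1,x_{\sigma(2)})\,\mathbf G_i(x_{\sigma(2)},x_{\sigma(3)})\cdots\mathbf G_i(x_{\sigma(m)},x_1)\big],$$
where $\sigma$ runs over the permutations of $\{2,\dots,m\}$. This is a sum over the oriented cycles through the $m$ points.

**Lemma 5.** *We have $F_1=F_2$.*

**Proof.** Take $\varphi_1,\dots,\varphi_m\in C_c^\infty(B_0)$ with disjoint supports. Put $\varphi=\sum t_l\varphi_l$, and transplant it to all the sheets of $M_i$. In the conformal case let
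$$c=e^{(n-2)\varphi/2},\qquad V=c^{-1}\Delta c,\qquad\nu=e^{2\varphi}.$$
In the case of potentials let $V=\varphi$ and $\nu=1$. In both cases the perturbed operator is similar to $Q=\nu^{-1}(-\Delta+V)$.

Fix an integer $k>n/2$. For $s=\kappa^2>1$ and small $t$, the number $\operatorname{Tr}(Q+s)^{-k}$ is the same on $M_1$ and $M_2$.

Put $P=-\Delta+V+s\nu$, and let a dot denote $\partial_{t_1}$. Since $P^{-1}=(Q+s)^{-1}\nu^{-1}$, we have
$$\partial_s^k(P^{-1}\dot P)=(-1)^kk!\,(Q+s)^{-k-1}\big(\nu^{-1}\dot V-Q\nu^{-1}\dot\nu\big).$$
This operator has order $-2k$, so it is of trace class and depends smoothly on $(t,s)$ in the trace norm. As $\dot Q=\nu^{-1}\dot V-\nu^{-1}\dot\nu Q$, its trace equals
$$(-1)^kk!\operatorname{Tr}\big((Q+s)^{-k-1}\dot Q\big),$$
which is a non-zero constant multiple of $\partial_{t_1}\operatorname{Tr}(Q+s)^{-k}$.

Now differentiate in $t_2,\dots,t_m$ at $t=0$. Because the supports are disjoint, $\partial_{t_l}P$ depends only on $t_l$. At $t=0$ it is multiplication by the transplant of $\mathcal L\varphi_l$, where
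$$\mathcal L=\tfrac{n-2}{2}\Delta+2s\quad\text{in the conformal case},\qquad\mathcal L=1\quad\text{for potentials}.$$
Using $\partial_{t_l}P^{-1}=-P^{-1}(\partial_{t_l}P)P^{-1}$, we get a sum of smoothing operators. Taking traces gives
$$\partial_s^k\int(F_1-F_2)\prod_{l=1}^m(\mathcal L\varphi_l)(x_l)\,dx_1\cdots dx_m=0 .$$
The integral is thus a polynomial in $s$. It tends to zero as $s\to\infty$, so it vanishes. Therefore
$$\mathcal L_{x_1}\cdots\mathcal L_{x_m}(F_1-F_2)=0$$
at distinct points, as an identity in $\mathcal R$. This proves the lemma for potentials and for $n=2$.

For $n\ge3$ we remove the operators $\mathcal L_{x_l}$ one at a time. Suppose $\Phi(x)$ is a smooth $\mathcal R$-valued function with locally uniform bounds and $\mathcal L\Phi=0$. Then $e^{-\sqrt\kappa}\Phi$ is the Laplace transform of a smooth function $w(x,t)$ which vanishes for $t<0$ and solves the *elliptic* equation
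$$\tfrac{n-2}{2}\Delta w+2\partial_t^2w=0.$$
By Aronszajn's theorem $w=0$, so $\Phi=0$. $\square$

### 4.2. Cycles with prescribed edges

In $F_i$ the points are visited in every order. We use the singularity of $G$ to prescribe half of the edges.

Let $r\ge2$, and let $x_1,y_1,\dots,x_r,y_r\in B_0$ be distinct. For $0\le j\le r$, consider the oriented cycles through these points in which $x_l$ and $y_l$ are adjacent for every $l\le j$. For each such cycle, omit these $j$ edges and take the trace of the product, in cyclic order, of the matrices $\mathbf G_i$ on the other edges. Let $S_i^j$ be the sum of these traces.

**Lemma 6.** *We have $S_1^j=S_2^j$ for all $j$.*

**Proof.** The case $j=0$ is Lemma 5. Assume the claim for $j-1$, and fix a real $\kappa>1$. Regard $x=x_j$ as a variable and put $y=y_j$. Near $y$,
$$\mathbf G_i(x,y)=G_0(x)\,\mathrm{Id}+\text{smooth},$$
where $G_0$ is one fixed diagonal entry of $\mathbf G_1(\cdot,y)$. Indeed, all the diagonal entries solve the same equation with the same point source.

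A cycle in which $x$ and $y$ are not adjacent contributes a function which is smooth at $x=y$. Consequently, with $\Phi=S_1^j-S_2^j$, the product $G_0\Phi$ extends smoothly across $y$.

In each term of $\Phi$ the point $x$ occurs in exactly one factor, and the other argument of that factor is not $y$. Hence $(-\Delta+\kappa^2)\Phi=0$ on the connected set obtained by deleting the other $2r-2$ points from $B_0$. This set contains $y$.

Suppose $\Phi\not\equiv0$. By Aronszajn's theorem $\Phi$ has a first non-zero Taylor term $p(\xi)$ in normal coordinates at $y$, and $p$ is a homogeneous harmonic polynomial. The leading term of $G_0\Phi$ is then $p\,G_{\rm eu}$.

For $n=2$ this term is a multiple of $p\log|\xi|$, which is impossible for a smooth function. For $n\ge3$ smoothness requires $p\,|\xi|^{2-n}$ to be a polynomial. This is impossible for odd $n$. It is impossible for even $n$ as well, because a non-zero harmonic polynomial is not divisible by $|\xi|^2$. Hence $\Phi=0$. $\square$

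Each point occurs in exactly one factor of every term of $S_i^r$. Extend $\mathbf G_i$ bilinearly to finite formal $\mathbb K$-linear combinations of points with disjoint supports. The identity $S^r_1=S^r_2$ then remains true when the $2r$ points are replaced by combinations with pairwise disjoint supports in $B_0$.

### 4.3. Proof of Proposition 1

Write $\mathbf G=\mathbf G_1\oplus\mathbf G_2$. For a finite set $Y\subset B_0$, let $\mathcal U_Y$ be the space of combinations $u$ of points of $B_0\setminus Y$ such that $\mathbf G(u,y)=0$ for all $y\in Y$. Put
$$\mathcal M_Y=\operatorname{span}_{\mathbb K}\{\mathbf G(u,u'):u,u'\in\mathcal U_Y\text{ have disjoint supports}\}.$$
These finite dimensional spaces decrease as $Y$ grows. Fix $Y$ for which the dimension is smallest, and put $\mathcal M=\mathcal M_Y$. Then $\mathcal M_{Y'}=\mathcal M$ for every finite $Y'\supset Y$, and $\mathcal M$ is closed under transposition.

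*Step 1. If a linear functional $\ell$ vanishes on $\mathcal M$, then $\ell(\mathbf G(x,y))$ has finite rank on $B\times B$.*

Take disjoint non-empty open sets $U,V\subset B_0\setminus Y$. Among the combinations supported in $U$, those in $\mathcal U_Y$ form a subspace of finite codimension, and likewise for $V$. The bilinear form $\ell\circ\mathbf G$ vanishes on the product of these two subspaces. So it has finite rank on $U\times V$, and Lemma 2 applies.

Apply the second part of Lemma 2 with $R=1$ and with both families of frames induced by one frame of $B$. It gives $\ell(\mathrm{Id})=0$. Since $\ell$ was any functional vanishing on $\mathcal M$, we have $\mathrm{Id}\in\mathcal M$.

*Step 2. For $X_1,\dots,X_r\in\mathcal M$ and $r\ge2$, the two diagonal blocks of $X_1\cdots X_r$ have equal traces.*

By linearity we may suppose that $X_1=\mathbf G(u_1',u_2)$ with $u_1',u_2\in\mathcal U_Y$. Add the supports of these two combinations to $Y$, obtaining $Y'$. Since $\mathcal M_{Y'}=\mathcal M$, we may next suppose that $X_2=\mathbf G(u_2',u_3)$ with $u_2',u_3\in\mathcal U_{Y'}$. Continue in this way up to $X_r=\mathbf G(u_r',u_1)$.

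The $2r$ combinations have disjoint supports. The matrix $\mathbf G$ vanishes between any two of them, except for the $r$ pairs just named. Substitute $u_j,u_j'$ for $x_j,y_j$ in $S_i^r$. Only the cycle $u_1,u_1',u_2,u_2',\dots,u_r,u_r'$ and its reverse contribute. Each gives the trace of the $i$-th block of $X_1\cdots X_r$. Lemma 6 proves the claim.

*Step 3.* Let $\mathcal A$ be the algebra generated by $\mathcal M$. By Steps 1 and 2, the $\mathcal A$-modules $\mathbb K^{A^1}$ and $\mathbb K^{A^2}$ have the same character.

They are semisimple. Indeed, $\mathcal A$ is closed under transposition and the standard bilinear form over $\mathbb K$ is anisotropic, so the orthogonal complement of a submodule is a complementary submodule.

In characteristic zero, finite dimensional semisimple modules with the same character are isomorphic [La, Ch. XVII, Cor. 3.8]. Let $T$ be an isomorphism. Each entry of $TX^{(1)}-X^{(2)}T$ is a linear functional of $X=X^{(1)}\oplus X^{(2)}$ which vanishes on $\mathcal M$. Step 1 completes the proof. $\square$

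## 5. Continuation of the local isometries

### 5.1. Blocks

Join $a\in A^1$ to $b\in A^2$ by an edge if $T_{ba}\ne0$. We call the connected components of this graph *blocks*. For a block $I$ put $I^i=I\cap A^i$. The matrix $T$ is the direct sum of invertible matrices $T_I$, so both $I^1$ and $I^2$ are non-empty.

Fix $c_0\in I$. Consider all germs, at points of $M$, of families $(\psi_c)_{c\in I}$ of local isometries into $M$ with $\psi_{c_0}=\mathrm{id}$. With the sheaf topology they form a Riemannian manifold. It is Hausdorff, because a local isometry is determined by its first jet.

Let $\Omega_I$ be the component which contains the germs of $(\iota_c\circ\iota_{c_0}^{-1})_{c\in I}$. It contains a copy of $B$. Evaluation gives local isometries $\pi_c:\Omega_I\to M$ which extend the maps $\iota_c$. Thus $\Omega_I$ is the largest manifold to which all the sheets of $I$ can be continued together.

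For blocks $I,J$ and sheets $b\in I^2$, $a\in J^1$, the $(b,a)$ entry of $T\mathbf G_1-\mathbf G_2T$ extends to $\Omega_I\times\Omega_J$ as
$$K_{ba}(x,y)=\sum_{a'\in I^1}T_{ba'}\,G(\pi_{a'}x,\pi_ay)-\sum_{b'\in J^2}G(\pi_bx,\pi_{b'}y)\,T_{b'a}.\tag{2}$$
It has finite rank by Proposition 1 and Lemma 2.

**Lemma 7.** *Let $(e_c)_{c\in I}$ and $(e'_{c'})_{c'\in J}$ be accessible from $\Omega_I$ and $\Omega_J$, and let $R\in O(n)$. The relation $e'_{c'}=e_cR$ is either empty or a bijection between $I$ and $J$. Its incidence matrix $E=E^1\oplus E^2$ satisfies $T_IE^1=E^2T_J$.*

**Proof.** The last formula is Lemma 2 applied to (2).

The frames $e_c$ are pairwise distinct. Otherwise two of the maps $\pi_c$ would agree on an open set, hence everywhere, whereas their images of $B$ are disjoint. The same holds for the frames $e'_{c'}$. So the relation is a bijection between a subset $I_*\subset I$ and a subset $J_*\subset J$.

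Exchanging the two families gives $T_J(E^1)^{\sf T}=(E^2)^{\sf T}T_I$. Hence
$$T_I\,E^1(E^1)^{\sf T}=E^2(E^2)^{\sf T}\,T_I.$$
The matrix $EE^{\sf T}$ is the coordinate projection onto $I_*$. Thus no edge joins $I_*$ to $I\setminus I_*$, and $I_*$ is empty or equal to $I$. The same argument applies to $J_*$. $\square$

### 5.2. Frontier points

Fix a block $I$ and write $\Omega=\Omega_I$. A family of frames $e=(e_c)_{c\in I}$ *belongs to $\Omega$* if $e_c=d\pi_c\circ f$ for a frame $f$ at some $x\in\Omega$.

In that case let $\tau=\tau(x)>0$ be the largest number not exceeding $\rho$ such that all the metrics $g^{e_c}$ agree on $\mathbb B_\tau$. By the construction of $\Omega$, the map $\exp_x\circ f$ is defined on $\mathbb B_\tau$, and $\pi_c\circ\exp_x\circ f=\pi^{e_c}$ there.

**Definition 3.** A *frontier point* is a pair $(e,p)$, where $e$ belongs to $\Omega$, $|p|=\tau<\rho$, and there is no neighbourhood of $p$ on which all the $g^{e_c}$ agree. Its *images* are the points $\pi^{e_c}(p)$, $c\in I$. It is *simple* if its images are pairwise distinct.

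If $\tau(x)<\rho$, then a frontier point exists on the sphere of radius $\tau(x)$. The next lemma is the main step of the proof. Near a frontier point, two different metrics produce an echo which spreads from that point. All the other significant terms in (2) form a wave which comes from a distance. Their arrival times are incompatible.

**Lemma 8.** *There is a finite set $Z\subset M$ which contains an image of every simple frontier point.*

**Proof.** Let $r$ be the sum of the ranks of the kernels $K_{ba}$ with $b\in I^2$ and $a\in I^1$. We show that there cannot be $r+1$ simple frontier points $(e^l,p^l)$, $0\le l\le r$, with pairwise disjoint sets of images. We can then take for $Z$ the images of a maximal such family.

Suppose these points exist. Let $L>0$ be a finite lower bound for the distances between their distinct images.

*Step 1: choice of sources.* Fix $l$, and work in the coordinates given by $e^l$. Write $g_c$ for the metrics, $d_c$ for the corresponding distances and $\pi_c$ for the charts. On $\mathbb B_\tau$ this agrees with the earlier meaning of $\pi_c$, once the points of $\mathbb B_\tau$ are regarded as points of $\Omega$.

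Write $c\sim c'$ if $g_c=g_{c'}$ near $p^l$. There are at least two equivalence classes, and $I$ is connected. Hence there are edges $(b,a)$ with $a\not\sim b$. Choose one for which $\mu=v(T_{ba})$ is smallest, and put
$$D(x,y)=G(\pi_ax,\pi_ay)-G(\pi_bx,\pi_by).$$
The relation $\sim$ and the objects $a,b,\mu,D$ depend on $l$.

Fix $\delta>0$ so small that, for every $l$, the $g_b$-ball $O$ of radius $3\delta$ about $p^l$ has the following properties:

- it is convex and lies in $\mathbb B_\rho$;
- its diameter is less than $L/10$ for every $g_c$;
- equivalent metrics agree on it.

For small $\varepsilon>0$ there are distinct points $x_l,y_l\in\mathbb B_\tau$, within distance $2\varepsilon$ of $p^l$, such that
$$v(D(x_l,y_l))<12\varepsilon.\tag{3}$$
Otherwise, apply Lemma 4 at the point $x'$ of the radial segment at distance $\varepsilon$ from $p^l$, with radii $\varepsilon/2$ and $2\varepsilon$. It gives an isometry between the $g_a$-ball and the $g_b$-ball of radius $2\varepsilon$ about $x'$ which is the identity near $x'$. Lemma 1 then gives $a\sim b$, a contradiction.

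*Step 2: removal of the finite rank term.* Regard $y_0,\dots,y_r$ as points of $\Omega$. By the choice of $r$ there are $\gamma_0,\dots,\gamma_r\in\mathbb K$, not all zero, such that
$$\sum_m\gamma_mK_{b'a'}(x,y_m)=0\qquad\text{for all }b'\in I^2,\ a'\in I^1,\tag{4}$$
wherever the terms are defined. Normalise so that $\min_mv(\gamma_m)=0$. Along a sequence $\varepsilon\to0$ this minimum is attained at one fixed index $l$. From now on we use the notation of Step 1 for this $l$, and we put $p=p^l$.

For $x\in O\cap\mathbb B_\tau$ with $x\ne y_l$, the $(b,a)$ equation in (4) reads
$$T_{ba}\gamma_l\,D(x,y_l)+N(x)+N'(x)=0,\tag{5}$$
where
$$N(x)=\sum_m\ \sum_{a'\sim b}\gamma_mT_{ba'}\,G(\pi_{a'}x,\pi_ay_m)-\sum_{(b',m)\ne(b,l)}\gamma_mT_{b'a}\,G(\pi_bx,\pi_{b'}y_m),$$
$$N'(x)=\sum_{\substack{a'\not\sim b\\ (a',m)\ne(a,l)}}\gamma_mT_{ba'}\,G(\pi_{a'}x,\pi_ay_m).$$
Here $a'$ runs over $I^1$ and $b'$ over $I^2$.

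For all $x\in O$, the two arguments of every Green's function in $N$ and $N'$ are at distance at least $L/2$. By (1) and the minimality of $\mu$,
$$v(N'(x))\ge\mu+L/2.$$
Moreover, $N$ is defined on all of $O$. It satisfies the hypotheses of Lemma 3 on $(O,g_b)$, because $g_{a'}=g_b$ on $O$ when $a'\sim b$.

*Step 3: comparison of arrival times.* Put $d_*=\min(d_a,d_b)$. By (1), $v(D(x,y_l))\ge d_*(x,y_l)$. Together with (3) and (5), this gives for small $\varepsilon$
$$t_N(x_l)\le\mu+12\varepsilon,\qquad t_N(x)\ge\mu+d_*(x,y_l)\quad\text{for }x\in O\cap\mathbb B_\tau,\ x\ne y_l .$$
By Lemma 3(b), there is $z$ with $d_b(z,x_l)=\delta$ and $t_N(z)\le\mu+12\varepsilon-\delta$. Lemma 3(a) now yields
$$d_*(x,y_l)\le d_b(x,z)-\delta+12\varepsilon .$$
Let $\varepsilon\to0$ along a subsequence on which $z$ converges. We obtain a point $z_0$ with $d_b(z_0,p)=\delta$ and
$$d_*(x,p)\le d_b(x,z_0)-\delta\qquad\text{for all }x\in O\cap\mathbb B_\tau .$$

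Take $x=p+t\theta$, where $\theta$ points into $\mathbb B_\tau$, and let $t\to0^+$. The metrics $g_a$ and $g_b$ agree at $p$. If $\omega$ is the unit tangent vector at $p$ of the $g_b$-geodesic to $z_0$, the first variation formula gives
$$|\theta|\le-\langle\theta,\omega\rangle$$
in this common metric. Thus every $\theta$ in an open half-space is a multiple of $\omega$. This is impossible, since $n\ge2$. $\square$

The images of a frontier point lie at distance $\tau(x)$ from the points $\pi_cx$. Either two of the images coincide, or one of them lies in $Z$. Hence, for every $x\in\Omega$,
$$\tau(x)\ge\min\Big\{\rho,\ \ \tfrac12\min_{c\ne c'}d(\pi_cx,\pi_{c'}x),\ \ \min_cd(\pi_cx,Z)\Big\}.\tag{6}$$

### 5.3. Completeness

Estimate (6) lets us continue the isometries along any path on which the sheets stay apart and avoid $Z$. Collisions of sheets do occur: they lie over the singular points of the base orbifold. We now pass around them, or reflect across them.

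**Proposition 2.** *The manifold $\Omega$ is complete.*

**Proof.** It suffices to show that there are no frontier points, since then $\tau=\rho$ everywhere.

Suppose $(e^0,p)$ is a frontier point. Let $e_c$ be the parallel transport of $e_c^0$ along the radial geodesic to $\pi^{e^0_c}(p)$. In the coordinates given by $e^0$, all the $e_c$ are the same frame at $p$. Geodesics leaving $p$ in directions close to the inward radial one start in $\mathbb B_\tau$, where the metrics agree. Hence $(e_c)$ is accessible, with a cone $\mathcal C$ around that direction.

We shall prove that the metrics $g^{e_c}$ agree near $0$. Then the maps $\pi^{e_c}\circ(\pi^{e_{c'}})^{-1}$, read in the coordinates given by $e^0$, are isometries near $p$. They equal the identity on an open set containing the last part of the radial segment, without its endpoint. By Lemma 1 all the $g^{e_c^0}$ agree near $p$, which is a contradiction.

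*Step 1: the local group.* Let $W$ be the set of $R\in O(n)$ such that $e_{c'}=e_cR$ for some $c,c'\in I$. By Lemma 7, composition with any $R\in W$ permutes the whole family $(e_c)$. So $W$ is a finite group.

Let $\Xi$ be the dense open cone of non-zero vectors which are fixed by no element of $W\setminus\{1\}$. Removing subspaces of codimension at least two does not disconnect an open set. Thus the components of $\Xi$ correspond to the chambers of the reflections in $W$, and $W$ permutes them transitively. Let $\Xi_0$ be a component which meets $\mathcal C$.

Choose $0<r_0<\rho/2$ so small that the balls of radius $2r_0$ about the distinct base points of the $e_c$ are disjoint, and meet $Z$ at most in their centres.

*Step 2: approximation of a ray.* Fix a unit vector $\theta\in\Xi_0$. Choose a unit speed polygonal path $\sigma:[0,\infty)\to\mathbb R^n$ with the following properties:

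- $\sigma(0)=0$, and $\sigma(u)\in\Xi_0$ for $u>0$;
- its first edge lies in $\mathcal C\cup\{0\}$;
- for $u\ge u_1$, with some $u_1>0$, it runs outwards along the ray $\mathbb R_+\theta$.

Put $\sigma_t(u)=t\sigma(u/t)$. There is $\alpha>0$, independent of $t$, such that
$$|\sigma_t(u)|\ge\alpha u,\qquad|\sigma_t(u)-R\sigma_t(u)|\ge\alpha u\quad\text{for }R\in W\setminus\{1\}.\tag{7}$$

Develop $\sigma_t$ starting from $e_c$. That is, let $e_c^t(u)$, $0\le u\le r_0$, be the parallel frame with $e_c^t(0)=e_c$ whose base point moves with velocity $e_c^t(u)\sigma_t'(u)$. Write this base point as $\pi^{e_c}(\xi_c^t(u))$.

In normal coordinates the Christoffel symbols are $O(|\xi|)$. For $u\le tu_1$, the frame therefore differs from the standard basis by $O(u^2)$, and $\xi_c^t(u)-\sigma_t(u)=O(u^3)$. For $u\ge tu_1$ we follow a geodesic whose initial point and frame are within $O(t^2)$ of those of the radial geodesic through $\sigma_t(tu_1)$ with its parallel frame. Altogether,
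$$\xi_c^t(u)-\sigma_t(u)=O(tu)\qquad\text{uniformly for }0<u\le r_0 .\tag{8}$$
Moreover, as $t\to0$, the frame $e^t_c(u)$ tends to the parallel transport of $e_c$ to $\pi^{e_c}(u\theta)$.

*Step 3: continuation.* Let $t$ be small and $0<u\le r_0$. By (7) and (8), $\xi^t_c(u)\ne0$, so the base points of the frames $e_c^t(u)$ avoid $Z$. They are also pairwise distinct. By the choice of $r_0$, a coincidence for $c\ne c'$ would require $e_{c'}=e_cR$ with $R\in W\setminus\{1\}$ and $\xi_c^t(u)=R\xi_{c'}^t(u)$. This is excluded by (7) and (8).

By accessibility, the family $(e_c^t(u))_c$ belongs to $\Omega$ for small $u>0$. By (6), $\tau$ stays bounded below while $u$ ranges over a compact subinterval of $(0,r_0]$. So the development continues in $\Omega$ up to $u=r_0$.

It follows that the curvature tensor has the same components in all the frames $e_c^t(u)$, $c\in I$. Letting $t\to0$, we get the same conclusion for the parallel transports of the $e_c$ along the ray $\theta$, up to length $r_0$.

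This holds for all unit vectors $\theta\in\Xi_0$. Since $W$ permutes the family $(e_c)$, it holds for all unit vectors in $\Xi$. By continuity it holds for all unit vectors. Cartan's theorem shows that the $g^{e_c}$ agree on $\mathbb B_{r_0}$. $\square$

## 6. Proof of Theorem 1 and of Corollaries 1 and 2

**Proof of Theorem 1.** Assume (i). A perturbation $h$ or $q$, placed in all the balls $\gamma\beta_j(B)$, gives a $\Gamma$-invariant operator on $\widehat M$ which descends to the perturbed operators on $M_1$ and $M_2$. If $\chi$ is the character of $\Gamma$ on one of its eigenspaces, the multiplicity of that eigenvalue on $M_i$ is
$$|H_i|^{-1}\sum_{\gamma\in H_i}\chi(\gamma).$$
By almost conjugacy this does not depend on $i$. So (ii) and (iv) hold. Clearly (ii) implies (iii).

Conversely, assume (iii) or (iv). In case (iii), pick $\varphi_0$ in the given open set and replace $g_B$ by $e^{2\varphi_0}g_B$. A Sunada marking for the new metrics is also one for the old metrics, since the change can be undone in the balls $\gamma\beta_j(B)$ in a $\Gamma$-invariant way. We may therefore use the results of Sections 4 and 5.

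For each block $I$, let $X_I$ be the universal cover of $\Omega_I$. By Proposition 2 it is complete. Hence the lifted maps $\pi_c:X_I\to M_i$, $c\in I^i$, are universal Riemannian coverings.

Let $\gamma:X_J\to X_I$ be an isometry. Since local isometries are determined by their first jets, the relation
$$\pi_c\circ\gamma=\pi_{c'},\qquad c\in I,\ c'\in J,\tag{9}$$
is of the type considered in Lemma 7. It is therefore empty or a bijection.

*The group.* Fix a block $I$ and sheets $a\in I^1$, $b\in I^2$. Let $\Lambda$ be the set of isometries $\gamma$ of $X_I$ for which (9), with $J=I$, is non-empty. Each of them permutes the maps $\pi_c$, $c\in I$. So $\Lambda$ is a group acting on $I^1$ and on $I^2$.

Both actions are transitive, because two universal coverings of $M_i$ differ by an isometry. The stabiliser $\Lambda_c$ of a sheet $c$ is the deck group of $\pi_c$. By Lemma 7, the matrix $T_I$, evaluated at a generic $\kappa$, is an isomorphism between the two permutation representations.

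Let $\Lambda_0$ be the kernel of the action of $\Lambda$ on $I$. It is a normal subgroup of finite index, contained in $\Lambda_a$ and in $\Lambda_b$. Put
$$\widehat M=\Lambda_0\backslash X_I,\qquad\Gamma=\Lambda/\Lambda_0,\qquad H_1=\Lambda_a/\Lambda_0,\qquad H_2=\Lambda_b/\Lambda_0 .$$
Then $\widehat M$ is closed and connected, and $\Gamma$ is a finite group of its isometries. The subgroups $H_i$ act freely, with quotients $M_i$. The permutation representations of $\Gamma$ on $H_1\backslash\Gamma$ and $H_2\backslash\Gamma$ have the same character, which means that $H_1$ and $H_2$ are almost conjugate.

*The marking.* For each block $J$, choose $c'\in J^1$ and an isometry $\gamma_J:X_J\to X_I$ with $\pi_a\circ\gamma_J=\pi_{c'}$. The relation (9) for $\gamma_J$ is then a bijection. So the covering maps of the block $J$ are exactly the maps $\pi_c\circ\gamma_J$, $c\in I$.

Lift $B\subset\Omega_J$ to $X_J$, apply $\gamma_J$ and project to $\widehat M$. Call the resulting map $\beta_J$. The embeddings $\iota_c$, $c\in J^i$, are then the projections to $M_i$ of the maps $\gamma\beta_J$, one for each coset $H_i\gamma$. In particular $\beta_J$ is an isometric embedding.

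Finally, suppose $\gamma\beta_J(x)=\gamma'\beta_{J'}(x')$. Projecting to $M_1$ shows that $J=J'$, $H_1\gamma=H_1\gamma'$ and $x=x'$. Then $\gamma'\gamma^{-1}\in H_1$ has a fixed point, so $\gamma=\gamma'$. The balls $\gamma\beta_J(B)$ are therefore pairwise disjoint, and (i) holds. $\square$

**Proof of Corollary 1.** A finite group of isometries of a connected manifold acts freely on a dense open set. The translates of a small ball in this set give a Sunada marking of any Sunada pair. Together with Theorem 1, this proves the first claim.

The set of metrics in the second claim is closed, by continuity of the eigenvalues. Suppose it has an interior point $h_0$. Then the marking of $(M_1[h_0],M_2[h_0])$ satisfies (iii), so it is a Sunada marking. Undoing the perturbation on $\widehat M$ shows that $M_1$ and $M_2$ form a Sunada pair. $\square$

**Proof of Corollary 2.** By Theorem 1 the marking is a Sunada marking, and $\widehat M$ is a common finite cover. If one of the $M_i$ is simply connected, then $H_i$ is trivial. Since $|H_1|=|H_2|$, both manifolds are then isometric to $\widehat M$.

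In general $|A^1|=m\,[\Gamma:H_1]$. Almost conjugate subgroups of index at most six are conjugate [Per], and conjugate subgroups have isometric quotients. $\square$

## References

[Ar] N. Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, *J. Math. Pures Appl.* 36 (1957), 235–249.

[Be] M. Belishev, An approach to multidimensional inverse problems for the wave equation, *Dokl. Akad. Nauk SSSR* 297 (1987), 524–527.

[BeK] M. Belishev, Y. Kurylev, To the reconstruction of a Riemannian manifold via its spectral data (BC-method), *Comm. Partial Differential Equations* 17 (1992), 767–804.

[Bé] P. Bérard, Transplantation et isospectralité I, *Math. Ann.* 292 (1992), 547–559.

[BKL] R. Bosi, Y. Kurylev, M. Lassas, Reconstruction and stability in Gel'fand's inverse interior spectral problem, arXiv:1702.07937.

[Br1] R. Brooks, Isospectral graphs and isospectral surfaces, *Sémin. Théor. Spectr. Géom.* 15 (1996–1997), 105–113.

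[Br2] R. Brooks, Non-Sunada graphs, *Ann. Inst. Fourier* 49 (1999), 707–725.

[Bu] P. Buser, *Geometry and Spectra of Compact Riemann Surfaces*, Birkhäuser, 1992.

[Ch] S. Chen, Constructing isospectral but nonisometric Riemannian manifolds, *Canad. Math. Bull.* 35 (1992), 303–310.

[CP] G. Cornelissen, N. Peyerimhoff, Twisted isospectrality, homological wideness and isometry, arXiv:2107.00253.

[dC] M. do Carmo, *Riemannian Geometry*, Birkhäuser, 1992.

[Go] C. Gordon, Isospectral closed Riemannian manifolds which are not locally isometric, *J. Differential Geom.* 37 (1993), 639–649.

[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.

[KKL] A. Katchalov, Y. Kurylev, M. Lassas, *Inverse Boundary Spectral Problems*, Chapman & Hall/CRC, 2001.

[KLW] Y. Kurylev, M. Lassas, R. Weder, Multidimensional Borg–Levinson theorem, *Inverse Problems* 21 (2005), 1685–1696.

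[KV] I. Klep, J. Volčič, Free loci of matrix pencils and domains of noncommutative rational functions, with an appendix by C. Procesi and Š. Špenko, arXiv:1512.02648.

[La] S. Lang, *Algebra*, revised third edition, Springer, 2002.

[Mi] J. Mikusiński, *Operational Calculus*, Pergamon Press, 1959.

[Pe] H. Pesce, Une réciproque générique du théorème de Sunada, *Compositio Math.* 109 (1997), 357–365.

[Per] R. Perlis, On the equation $\zeta_K(s)=\zeta_{K'}(s)$, *J. Number Theory* 9 (1977), 342–360.

[Sc] D. Schueth, Continuous families of isospectral metrics on simply connected manifolds, *Ann. of Math.* 149 (1999), 287–308.

[Su] T. Sunada, Riemannian coverings and isospectral manifolds, *Ann. of Math.* 121 (1985), 169–186.

[Ta] D. Tataru, Unique continuation for solutions to PDE's; between Hörmander's theorem and Holmgren's theorem, *Comm. Partial Differential Equations* 20 (1995), 855–884.

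[Vi] M.-F. Vignéras, Variétés riemanniennes isospectrales et non isométriques, *Ann. of Math.* 112 (1980), 21–32.
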